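\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Main Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\title[A larger gap than moonshine]{A conformal field theory of central charge $24$ with a larger gap than the moonshine theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a unitary rational conformal field theory of central charge $24$ in which every non-vacuum Virasoro primary, of any spin, has scaling dimension strictly greater than two. The theory built from the moonshine module therefore does not have the largest gap at its central charge. Our theory is an asymmetric orbifold, with discrete torsion, of the vertex operator algebra of the Niemeier lattice with root system $A_4^6$. The orbifold group is solvable, and all of the computations are carried out by hand.
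\end{abstract}

\maketitle

\section{Introduction}

The moonshine module $V^\natural$ was constructed by Frenkel, Lepowsky, and Meurman \cite{FLM}. It is a holomorphic vertex operator algebra of central charge $24$ with graded dimension
\[ q^{-1}+196884q+21493760q^2+\cdots. \]
It has no vectors of weight one, and modular invariance forces every holomorphic vertex operator algebra of this central charge to have primary vectors of weight at most two. In this sense $V^\natural$ is extremal, a notion introduced by H\"ohn \cite{Hoehn}. In 2007, Witten \cite{Witten} proposed that the full conformal field theory $V^\natural\otimes\overline{V^\natural}$ describes pure gravity in three dimensions at the most negative allowed value of the cosmological constant.

Witten's argument assumes that the theory is the product of a holomorphic and an antiholomorphic factor. Without this assumption, the state space of a theory is graded by two weights $h$ and $\bar h$. The sum $\Delta=h+\bar h$ is the scaling dimension, and the least scaling dimension of a non-vacuum Virasoro primary is called the \emph{gap}. The gap of the moonshine theory is $2$. Hellerman \cite{Hellerman} showed that modular invariance bounds the gap in terms of the central charge $c$, and the modular bootstrap has since sharpened his bound (see \cite{CLWY}). At $c=24$ these bounds are well above $2$. This leaves open the question of whether any theory of central charge $24$ has a larger gap than the moonshine theory.

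A gap greater than two is difficult to arrange at any central charge, because it excludes all relevant and marginal operators, including every current of spin one or two other than the stress tensors. Gem\"unden and Keller \cite{GK1,GK2} searched for holomorphic theories with few light states among lattice orbifolds, and showed that non-abelian groups do better than abelian ones. Keller, Roberts, and Roberts \cite{KRR} continued this program with the Barnes--Wall lattices. Most recently, Ji and Tian \cite{JT} took up the problem of constructing full theories with gap greater than two, by combining lattice geometry with finite symmetry groups. We know of no earlier example with $c\le 24$.

In this work we answer the question above. By a rational conformal field theory we mean a modular invariant conformal full field algebra, in the sense of Huang and Kong \cite{HK}, whose left and right chiral algebras are strongly rational.

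\begin{theorem}
There is a unitary rational conformal field theory with central charges $c=\bar c=24$ in which the states of scaling dimension less than $2+\frac1{144}$ are spanned by the vacuum and the two stress tensors. In particular, its gap is strictly larger than that of $V^\natural\otimes\overline{V^\natural}$.
\end{theorem}

Since $c/12=2$, the theory has no non-vacuum primaries at or below the black hole threshold of three-dimensional gravity, whether this is taken to be $c/12$ or $(c-1)/12$. We do not determine the largest possible gap at $c=24$.

We begin with the vertex operator algebra $V$ of the Niemeier lattice with root system $A_4^6$, and a group $G$ of automorphisms of order $5^6\cdot 72$. The group is built from the Heisenberg subgroups of the six copies of $SU(5)$, whose action on $\mathfrak{sl}_5$ is the grading of Patera and Zassenhaus \cite{PZ}. It is large enough that $V^G$ has no primaries of weight one or two. We then pair left-moving and right-moving $V^G$-modules, using two classical devices. First, the orbifold is asymmetric in the sense of Narain, Sarmadi, and Vafa \cite{NSV}: the two actions of $G$ differ by an automorphism $\alpha$. This removes all light states except possibly four kinds of twisted ground states, of dimensions $\frac53$, $\frac{16}9$, $\frac{23}{12}$, and $\frac{95}{48}$. Each of these is twisted by an element of order divisible by three. Second, we introduce Vafa's discrete torsion \cite{Vafa} on the Sylow $3$-subgroup, which removes all four at once. The categorical framework for such pairings is due to Davydov \cite{Davydov} and to Evans and Gannon \cite{EG}.

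The paper is arranged as follows. Section \ref{code} describes a code over $\F_5$ and bounds the weights of its words. Section \ref{group} defines $G$ and $\alpha$. In Section \ref{construction} we construct the theory and compute the twisted modules of a single $A_4$ factor. In Section \ref{spec1} we treat the sectors twisted by inner automorphisms. In Section \ref{spec2} we treat the remaining sectors and prove the Main Theorem.

\section{The code}\label{code}

In this section we define the glue code of our lattice and the rule that will pair left-movers with right-movers.

Let $\F=\F_{25}$, with conjugation $\bar a=a^5$, trace $\Tr$, and norm $\Nm$. Fix a generator $\gamma$ of $\F^\times$ with $\gamma^6=2$, and put $\mu=\gamma^2$. Then $\mu$ has order $12$ and $\mu^3=2$. It follows that $\mu=1+\theta$ with $\theta^2=2$, and that $\mu^{-1}=-1+\theta$. The non-zero squares in $\F$ are the powers of $\mu$, that is, the elements of norm $\pm1$. They include $\F_5^\times$.

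We index the coordinates of $\F_5^6$ by $j=0,\dots,5$, use the standard dot product, and identify a word $b$ with the polynomial $b(T)=\sum_j b_jT^j$. Define
\[
w=(2^j)_j,\qquad X=\{(\Tr(x\mu^j))_j : x\in\F\},\qquad Y=\{(\Tr(y\mu^{-j}))_j: y\in \F\}.
\]
We identify $X$ and $Y$ with $\F$ through $x$ and $y$. The sum $\sum_j\mu^{kj}$ vanishes when $k$ is even and not divisible by $12$. Hence
\[ w^\perp=\{b: b(2)=0\}=\langle w\rangle\oplus X\oplus Y, \]
the subspaces $X$ and $Y$ are isotropic, and the pairing between them is $\Tr(xy)$. The components of $b\in w^\perp$ in $X$ and $Y$ are
\[ x(b)=b(\mu^{-1}),\qquad y(b)=b(\mu). \]
In particular, $C:=\langle w\rangle\oplus X$ is a self-dual code. The shift
\[ \sigma(b_0,\dots,b_5)=(b_1,\dots,b_5,-b_0) \]
multiplies $w$ by $2$, $X$ by $\mu$, and $Y$ by $\mu^{-1}$.

We now define
\begin{equation}\label{B}
B:=\{(b,b')\in w^\perp\times w^\perp : x(b')=\gamma\, x(b),\ \ y(b')=\gamma^{-1}y(b)\}.
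\end{equation}
For a word $b$, let $n_1$ be the number of entries equal to $\pm1$ and $n_2$ the number equal to $\pm2$, and set
\[ |b|:=\tfrac15(2n_1+3n_2),\qquad \nu(b):=n_1-n_2. \]

\begin{Lemma}\label{codelemma}
The following statements hold.
\begin{enumerate}
\item Every non-zero word of $C$ has at least three non-zero entries.
\item If $(b,b')\in B$ is non-zero, then $|b|+|b'|\ge \frac{11}5$.
\item If $(b,b')\in B$, then $-9\le \nu(b)+\nu(b')\le 9$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Shifting a word, or multiplying it by a scalar, multiplies $x(b)$ and $y(b)$ by squares. No word of $w^\perp$ has exactly one non-zero entry. Up to shifts and scalars, the words with exactly two are
\[
\begin{array}{c|ccc}
b & 1-3T & 1+T^2 & 1-2T^3\\ \hline
x(b) & 4+2\theta & 4+3\theta & 0\\
y(b) & 3+2\theta & 4+2\theta & 2
\end{array}
\]
None of these has $y(b)=0$, which proves (1). The elements $4+2\theta$ and $4+3\theta$ have norm $3$. So for a word of $w^\perp$ with two non-zero entries, either $x(b)$ is a non-square, or $x(b)=0$ and $y(b)$ is a non-zero square. Since $\gamma$ is a non-square, the two halves of an element of $B$ cannot both be such words.

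Let $(b,b')\in B$. Since $\nu(b)\equiv b\cdot b=2\Tr(x(b)y(b))$ modulo $5$, we have
\begin{equation}\label{cong}
\nu(b)\equiv\nu(b')\pmod 5.
\end{equation}
If one of $b,b'$ lies in $\langle w\rangle$ then both do, and the non-zero multiples of $w$ have $|b|=3$. Otherwise each has at least two non-zero entries, and one has at least three. Then $|b|+|b'|\le2$ would force exactly five non-zero entries in all, each equal to $\pm1$. This gives $\{\nu(b),\nu(b')\}=\{2,3\}$, contrary to \eqref{cong}. We have proved (2).

Multiplication by $2$ preserves $B$ and changes the sign of $\nu$, so for (3) it suffices to rule out $\nu(b)+\nu(b')\ge10$. By \eqref{cong}, this inequality would give $\nu(b)=\nu(b')\in\{5,6\}$. We claim that $x(b)$ is a non-zero square whenever $b\in w^\perp$ and $\nu(b)\ge5$. As $\gamma$ is a non-square, the claim implies (3).

Such a word has five or six non-zero entries, all equal to $\pm1$. Write $b(T)=p(-T^2)+Tq(-T^2)$ with $p$ and $q$ of degree at most two, and let $\eta=-\mu^{-2}$, an element of order three. Then
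\[ p(1)+2q(1)\equiv0\pmod5,\qquad x(b)=p(\eta)+\mu^{-1}q(\eta), \]
where we regard $p(1)$ and $q(1)$ as integers. If there are six non-zero entries, then $(p(1),q(1))$ is $\pm(3,1)$ or $\pm(1,-3)$. So one of $p(\eta)$, $q(\eta)$ is zero and the other has the form $\pm2\eta^k$, and $x(b)$ is a non-zero square. If there are five, we may shift so that $b_0=0$, and then $(p(1),q(1))=\pm(2,-1)$. In this case
\[ \pm x(b)=-1+2\mu^{-1}\eta^k\in\{2\mu,\ 3,\ 2\bar\mu\}, \]
and these are squares.
\end{proof}

\section{The group}\label{group}

Identify $A_4^*/A_4$ with $\F_5$, and let $N$ be the lattice obtained by gluing $A_4^6$ along $C$. It is even and unimodular, and by Lemma \ref{codelemma}(1) its root system is $A_4^6$. Let $U=V_{A_4}$, which is the level one vertex operator algebra of $\mathfrak{sl}_5$, and let $A=U^{\otimes6}$. The irreducible $A$-modules $A_b$ are indexed by $b\in\F_5^6$, and $A_b$ has lowest weight $|b|$. We set
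\[ V:=V_N=\bigoplus_{c\in C}A_c. \]
The group $K=SU(5)^6$ acts on $V$. Its center is $\F_5^6$, and a central element $z$ acts on $A_c$ by $\zeta^{z\cdot c}$, where $\zeta=e^{2\pi i/5}$. So the kernel of the action is $C$. Put $Z=\F_5^6/C$.

We next recall the Heisenberg subgroup of $SU(5)$. The formula $[a,a']=(a\bar a'-\bar aa')/\theta$ defines a symplectic form on the $\F_5$-vector space $\F$. There are matrices $W(v)\in SU(5)$, for $v\in\F$, with
\[ W(v)W(v')=\zeta^{[v,v']}W(v+v'). \]
Those with $v\neq0$ form a basis of $\mathfrak{sl}_5$, and each of them has all five fifth roots of unity as eigenvalues. For $m\in\langle\mu\rangle$, the linear map
\[ W(v)\mapsto \Nm(m)\,W(\Nm(m)mv) \]
is an automorphism of $\mathfrak{sl}_5$. We write $\phi_m$ for this map, and for the corresponding automorphisms of $U$ and of $SU(5)$. On $SU(5)$ we have $\phi_m(W(v))=W(mv)$, and $m\mapsto\phi_m$ is a homomorphism. If the order $n$ of $m$ divides $6$, then $\phi_m$ is inner. If $n$ is $4$ or $12$, then $\phi_m$ is outer and inverts the center. In every case $\langle\phi_m\rangle$ permutes the $24$ lines $\C W(v)$ freely, so that
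\begin{equation}\label{regular}
\text{each $n$-th root of unity has multiplicity $24/n$ as an eigenvalue of $\phi_m$ on $\mathfrak{sl}_5$.}
\end{equation}

Let $D=\F^2$. For $d=(d_1,d_2)\in D$, define
\[ e_j(d)=\gamma^jd_1+\bar\gamma^jd_2,\qquad \mathbf W(d)=\big(W(e_0(d)),\dots,W(e_5(d))\big)\in K. \]
We compute that
\[ [e_j(d),e_j(d')]=2^j\big([d_1,d_1']+[d_2,d_2']\big)+\Tr\big(\mu^j(d_1\bar d_2'-d_1'\bar d_2)/\theta\big). \]
As $j$ varies this is a word of $C$. Therefore $\mathbf W$ embeds $D$ as a subgroup of $K/C$. The central subgroup $Y$ also embeds in $K/C$, and we put $P=Y\times D$.

Define commuting automorphisms of $K$ by
\[ r(g_0,\dots,g_5)=(g_1,\dots,g_5,\phi_2(g_0)),\qquad t(g_0,\dots,g_5)=(\phi_{\gamma^8}(g_0),\dots,\phi_{\gamma^8}(g_5)). \]
They generate a group $R\cong\Z/24\Z\times\Z/3\Z$. On the center of $K$, the automorphism $r$ acts as $\sigma$ and $t$ acts trivially, so $R$ preserves $C$. Since $e_6=2e_0$, it also preserves $P$, on which it acts by
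\begin{equation}\label{action}
r(y,d_1,d_2)=(\mu^{-1}y,\gamma d_1,\bar\gamma d_2),\qquad t(y,d_1,d_2)=(y,\gamma^8d_1,\gamma^8d_2).
\end{equation}
By the description of $\Aut(V_N)$ in \cite{DN}, every automorphism of $V_1=\mathfrak{sl}_5^{\oplus 6}$ that preserves $C$ extends to $V$, uniquely up to an element of $Z$. The orders of $Z$ and $R$ are coprime, so $R$ lifts to a subgroup of $\Aut(V)$ by the Schur--Zassenhaus theorem. We fix a lift and define
\[ G:=P\rtimes R,\qquad S:=Y\rtimes R\cong G/D. \]
The elements of $R$ that are inner on $V_1$ form the subgroup $R_0=\langle r^{12},t\rangle$ of order six. Each of them acts on $V$ as an element $(g,\dots,g)\in K$ of the same order, because this is its only extension to $V$ of order prime to $5$.

Finally, we define an automorphism $\alpha$ of $G$ by requiring it to be the identity on $R$ and setting
\[ \alpha(y,d_1,d_2)=(\gamma^{-1}y,\ d_1,\ \bar\gamma d_2). \]
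The next two lemmas record the properties of $\alpha$ that we need.

\begin{Lemma}\label{twelve}
The twelve $\F$-linear maps $e_j$ and $e_j\circ\alpha$ from $D$ to $\F$, for $0\le j\le5$, have distinct kernels. In particular, any two of them together give an isomorphism $D\to\F^2$.
\end{Lemma}

\begin{proof}
The kernels are the lines $d_1=-\gamma^{4j}d_2$ and $d_1=-\gamma^{4j+5}d_2$.
\end{proof}

\begin{Lemma}\label{cohom}
The automorphism $\alpha$ acts trivially on $H^3(G,\C^\times)$, and every class in $H^3(S,\C^\times)$ is inflated from $R$.
\end{Lemma}

\begin{proof}
The orders of $P$ and $R$ are coprime, so
\[ H^3(G,\C^\times)=H^3(R,\C^\times)\oplus H^3(P,\C^\times)^R,\qquad H^3(P,\C^\times)\cong \mathrm{Sym}^2P^*\oplus\Lambda^3P^*. \]
After extending scalars to $\F$, the dual space $P^*$ has a basis of coordinate functions on which $r$ and $\alpha$ act by the following powers of $\gamma$:
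\[
\begin{array}{c|rrrrrr}
 & d_1&\bar d_1&d_2&\bar d_2&y&\bar y\\ \hline
r&1&5&5&1&-2&-10\\
\alpha&0&0&5&1&-1&-5
\end{array}
\]
Thus $r$ has no invariants in the symmetric square, and its invariants in the exterior cube are spanned by $d_1\wedge\bar d_2\wedge y$ and $\bar d_1\wedge d_2\wedge\bar y$. Both are fixed by $\alpha$, which gives the first statement. The same table shows that $H^3(Y,\C^\times)^R=0$, which gives the second.
\end{proof}

\section{The construction}\label{construction}

We use three standard facts from orbifold theory. A prime denotes the contragredient of a module.

\begin{enumerate}
\item[(O1)] For $g\in\Aut(V)$ of finite order $n$, there is a unique irreducible $g$-twisted module $V_g$. Its weights lie in $h+\frac1n\Z_{\ge0}$ for some $h\in\frac1{n^2}\Z$ \cite{DLM,EMS}.
\item[(O2)] If $H\le\Aut(V)$ is finite and solvable, then $V^H$ is strongly rational \cite{CM}. Its module category is the Drinfeld center of $\mathrm{Vec}_H^\omega$ for a normalized $3$-cocycle $\omega$ \cite{DNR}. The centralizer $C_H(g)$ acts on $V_g$ by a projective representation $\pi_g$, whose multiplier is the transgression of $\omega$. As $g$ runs over representatives of the conjugacy classes, the multiplicity spaces of these representations list the irreducible $V^H$-modules, each once \cite{DRX}. Passing to a subgroup of $H$ restricts $\omega$ and the $\pi_g$.
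\item[(O3)] If $F$ is a braided autoequivalence of the module category of $V^H$, then the sum $\bigoplus_M M\otimes F(M)'$ over the irreducible modules is a Lagrangian algebra \cite{DNO}. It is therefore the state space of a rational conformal field theory, with the second factor right-moving \cite{Kong,HK,KR}.
\end{enumerate}

We apply these with $H=G$. By Lemma \ref{cohom}, we may choose $\omega$ so that its restriction to $S$ is inflated from a normalized cocycle on $R$. By the same lemma, there is a normalized $2$-cochain $\psi$ on $G$ whose coboundary is $\alpha^*\omega/\omega$. The cocycles $\alpha^*\omega$ and $\omega$ agree on $S$, so $\psi|_S$ is a cocycle. Multiplying $\psi$ by a cocycle inflated from $G/D$, we arrange that $\psi|_S$ is the inflation of the bicharacter
\[ \beta(r^it^k,\ r^{i'}t^{k'})=e^{2\pi\sqrt{-1}\,ik'/3} \]
of $R$. The pair $(\alpha,\psi)$ defines a tensor autoequivalence of $\mathrm{Vec}_G^\omega$, and hence a braided autoequivalence $F$ of its center. We let $\cH$ be the theory that (O3) attaches to $F$.

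\begin{Proposition}\label{theory}
The theory $\cH$ is a unitary rational conformal field theory with $c=\bar c=24$. Its state space is the sum, over representatives $g$ of the conjugacy classes of $G$, of the sectors
\[ \cH_g=\big(V_g\otimes V_{\alpha(g)}'\big)^{C_G(g)}. \]
Here $a\in C_G(g)$ acts by $\pi_g(a)$ on the first factor, by the dual of $\pi_{\alpha(g)}(\alpha(a))$ on the second, and by the scalar $\psi_g(a)=(\psi(g,a)/\psi(a,g))^{\pm1}$, with a sign fixed by convention. Every state has $h-\bar h\in\Z$.
\end{Proposition}

\begin{proof}
The functor $F$ sends the simple object labeled by $g$ and a projective representation of $C_G(g)$ to the one labeled by $\alpha(g)$ and the same representation, transported by $\alpha$ and multiplied by $\psi_g$. The formula for $\cH_g$ now follows from (O2) and Schur's lemma. Spins are integral because $F$ preserves twists.

For unitarity, note that $V$ is unitary and that $G$ is conjugate to a group of unitary automorphisms. So $V^G$ is unitary. By \cite{OAI}, its module category is unitary and is unitarily equivalent to the representation category of its conformal net. The functor $F$ is isomorphic to a unitary one \cite{Reutter}, and so $\cH$ is the vacuum space of a two-dimensional conformal net \cite{BKL}. (Unitarity is not used below.)
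\end{proof}

The purpose of $\beta$ is the following observation.

\begin{Lemma}\label{torsion}
Let $u\in R$ have order divisible by three, and let $L$ be a one-dimensional weight space of $V_u$. Then $L\otimes L'$ does not contribute to $\cH_u$.
\end{Lemma}

\begin{proof}
The group $R$ centralizes $u$ and is fixed pointwise by $\alpha$. The factors $\pi_u(a)$ and its dual cancel on $L\otimes L'$, so $R$ acts there by $\psi_u$. For $u=r^it^k$ this character is trivial on $R$ only if $i\equiv k\equiv0\pmod3$, and then the order of $u$ divides $8$.
\end{proof}

To bound the weights in each sector, we need the twisted modules of one factor $U$.

\begin{Lemma}\label{local}
Let $m\in\langle\mu\rangle$ have order $n$.
\begin{enumerate}
\item If $n$ divides $6$, there are five irreducible $\phi_m$-twisted $U$-modules $U^m_k$, for $k\in\F_5$, with the following lowest weights:
\[
\begin{array}{c|cccc}
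 & n=1&n=2&n=3&n=6\\ \hline
k=0&0&1/4&2/9&5/36\\
k=\pm1&2/5&3/20&13/45&37/180\\
k=\pm2&3/5&7/20&7/45&43/180
\end{array}
\]
For $n=6$ and $k=0$, the lowest weight space is one-dimensional and the next weight is $\frac5{36}+\frac13$.
\item If $n$ is $4$ or $12$, there is a unique irreducible $\phi_m$-twisted $U$-module. Its lowest weight is $\frac3{16}$ for $n=4$. For $n=12$ it is $\frac{23}{144}$, and the lowest weight space is one-dimensional.
\item For $v\ne0$, every weight of an $\Ad W(v)$-twisted $U$-module is at least $\frac15$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\xi=(\xi_1,\dots,\xi_5)$ have sum zero, with $\xi_1\ge\dots\ge\xi_5\ge\xi_1-1$. The irreducible modules twisted by $\exp(2\pi i\xi)$ are the lattice modules attached to the five cosets of $A_4$ in $A_4^*$, shifted by $\xi$. For $0\le k\le4$, the one attached to the $k$-th coset has lowest weight
\begin{equation}\label{alcove}
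\tfrac12|\xi|^2-(\xi_1+\dots+\xi_k)+\tfrac1{10}k(5-k).
\end{equation}
For $\xi=(\frac25,\frac15,0,-\frac15,-\frac25)$ this is always $\frac15$, which proves (3).

In (1), write $\phi_m=\Ad g$ with $g\in SU(5)$ of order $n$. By \eqref{regular}, every non-identity power of $g$ has trace of absolute value one. Together with $\det g=1$, this determines the eigenvalues of $g$. For $n=2,3,6$ we find that $g$ is conjugate to $\exp(2\pi i\xi)$ with
\[ \xi=(\tfrac12,0,0,0,-\tfrac12),\qquad (\tfrac13,\tfrac13,0,-\tfrac13,-\tfrac13),\qquad(\tfrac13,\tfrac16,0,-\tfrac16,-\tfrac13), \]
respectively. The table follows from \eqref{alcove}. For the last $\xi$, the minimum of $\frac12|\lambda|^2-(\xi,\lambda)$ over non-zero $\lambda\in A_4$ is $\frac13$, attained at a root. This gives the last assertion of (1).

In (2), the twisted module is unique because $\phi_m$ fixes only one irreducible $U$-module \cite{DLM}. The automorphism $\phi_m$ is conjugate to $\vartheta\exp(2\pi i\,\mathrm{ad}\,\xi)$, where $\vartheta(a)=-a^{\mathrm T}$ and $\xi=(\xi_1,\xi_2)$ lies in a Cartan subalgebra of the fixed algebra $\mathfrak{so}_5$. Its eigenvalues on $\mathfrak{sl}_5$ are $e^{2\pi is}$, where $s$ runs over
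\[ 0,\ 0,\ \tfrac12,\ \tfrac12,\quad \pm\xi_j,\quad \pm\xi_j+\tfrac12,\quad \pm\xi_1\pm\xi_2,\quad \pm\xi_1\pm\xi_2+\tfrac12,\quad \pm2\xi_j+\tfrac12. \]
The $\vartheta$-twisted module is the basic module of type $A_4^{(2)}$, and its lowest weight is $\frac14$ \cite{FLM}. Its character \cite[\S12.13]{Kac}, shifted by $\xi$, shows that the $\phi_m$-twisted module has
\begin{equation}\label{outerchar}
\tr q^{L_0}=\sum_{\lambda\in(\Z+\frac12)^2}q^{\frac18+\frac14|\lambda+2\xi|^2}\prod_{k>0}(1-q^{k/2})^{-2}.
\end{equation}
Neither the eigenvalues nor \eqref{outerchar} change if we swap the $\xi_j$, change their signs, or translate them by $\frac12$. So we may assume that $\frac14\ge\xi_1\ge\xi_2\ge0$. We have $n\xi_j\in\Z$, and by \eqref{regular} the eigenvalue $1$ has multiplicity $24/n$. This forces $\xi=(\frac14,0)$ for $n=4$ and $\xi=(\frac16,\frac1{12})$ for $n=12$. Substituting into \eqref{outerchar} gives (2).
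\end{proof}

Since $P$ and $R$ have coprime orders, every element of $G$ is conjugate to a product $pu$ with $u\in R$ and $p\in C_P(u)$. We consider $u\in R_0$ and $u\notin R_0$ in turn.

\section{The spectrum I}\label{spec1}

In this section $u\in R_0$, so that $u$ acts on each factor of $A$ as $\phi_m$ for some $m$ of order dividing $6$. For $b\in\F_5^6$, put $A^u_b=\bigotimes_jU^m_{b_j}$. If $y\in Y$, then $yu$ lies in a torus of $K/C$, and $V_{yu}$ is a shifted lattice module. Thus
\[ V_{yu}=\bigoplus_{b\in C\pm y}A^u_b, \]
where the sign depends only on conventions and plays no role. We first show that the code $B$ governs these sectors.

\begin{Lemma}\label{pairing}
For $u\in R_0$ and $y\in Y$, the sector $\cH_{yu}$ is contained in the sum of those spaces $A^u_b\otimes(A^u_{b'})'$ with $(b,b')\in B$ and $y(b)=\pm y$.
\end{Lemma}

\begin{proof}
Since $\omega|_S$ is inflated from $R$, the restriction of $\pi_{yu}$ to $Y$ is a linear representation. We claim that $y'\in Y$ acts on $A^u_b$ by $\zeta^{y'\cdot b}$.

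The group $S_0=Y\times R_0$ lies in a torus, so $V^{S_0}$ is a lattice vertex operator algebra. Its irreducible modules form an abelian group under fusion. Each of them lies in some $A^u_b$, for some $u\in R_0$, and the class of $b$ in $w^\perp/\langle w\rangle=X\oplus Y$ is a homomorphism $f$ on this group. Indeed, the shifts $\xi$ lie in $\frac16A_4$, so $b$ is the $5$-primary part of the lattice coset.

On the other hand, $\omega|_{S_0}$ is inflated from $R_0$. By (O2), the fusion group is therefore the product of $Y\oplus\widehat Y$ with a group of order $36$. The coordinates in $Y\oplus \widehat Y$ record the twist $y$ and the character by which $Y$ acts. The map $f$ kills the factor of order $36$. Its restriction to $Y\oplus\widehat Y$ commutes with conjugation by $r$, which acts on $Y\oplus\widehat Y$ in the natural way because $\omega|_S$ is trivial whenever one of its arguments lies in $Y$. The $\langle r\rangle$-modules $X$ and $Y$ are irreducible and non-isomorphic, so $f$ maps the summand $Y$ into $Y$. Hence the $X$-component of $f$ depends only on the character of $Y$, and we can read this dependence off from $V$ itself. There $y'$ acts on $A_c$ by $\zeta^{y'\cdot c}$, and the claim follows.

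Now $\psi_{yu}$ is trivial on $Y$. So if $A_b^u\otimes(A^u_{b'})'$ contributes to $\cH_{yu}$, then
\[ \Tr(y'x(b))=\Tr(\gamma^{-1}y'x(b'))\qquad\text{for all }y'\in\F. \]
This says that $x(b')=\gamma x(b)$. We also have $y(b')=\gamma^{-1}y(b)$, since the right-movers are twisted by $\alpha(y)u$.
\end{proof}

\begin{Lemma}\label{vacuum}
The $G$-invariant states of $A\otimes A'$ of dimension at most two are spanned by the vacuum and the two stress tensors.
\end{Lemma}

\begin{proof}
The current $W(v)$ in the $j$-th factor is an eigenvector for $D$. Its character is non-trivial and factors through $e_j$ for a left-mover, and through $e_j\circ\alpha$ for a right-mover. By Lemma \ref{twelve}, there are no $D$-invariants among the currents, or among products of two currents from different ones of the twelve factors.

It remains to consider the weight two space of a single factor. Its $D$-invariants are spanned by the vectors
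\[ Q(v)=W(v)_{-1}W(-v)_{-1}\mathbf 1=Q(-v),\qquad v\neq0. \]
The element $r^6$ acts on each factor as $\phi_2$, and sends $Q(v)$ to $Q(2v)$. So the invariants of $D$ and $r^6$ are spanned by the vectors $Q(v)+Q(2v)$. The matrices $W(\pm v)$ and $W(\pm2v)$ span a Cartan subalgebra of $\mathfrak{sl}_5$, and $\frac15(Q(v)+Q(2v))$ is the conformal vector of the Heisenberg algebra that it generates. At level one this is the conformal vector of $U$. Finally, $r$ permutes the six left-moving factors transitively, and likewise the six right-moving factors.
\end{proof}

\begin{Proposition}\label{inner}
Let $u\in R_0$ and $p\in C_P(u)$. Apart from the vacuum and the two stress tensors, every state of $\cH_{pu}$ has $\Delta\ge\frac{61}{30}$.
\end{Proposition}

\begin{proof}
First let $u=1$, and write $p=yd$. If $d\ne0$, then at least eleven of the twelve values $e_j(d)$ and $e_j(\alpha(d))$ are non-zero, by Lemma \ref{twelve}. Lemma \ref{local}(3) then gives $\Delta\ge\frac{11}5$. If $d=0$, we apply Lemma \ref{pairing}. The summands with $(b,b')\neq0$ have $\Delta\ge\frac{11}5$, by Lemma \ref{codelemma}(2). The remaining summand is $A\otimes A'$, which has integer weights and is covered by Lemma \ref{vacuum}.

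If $u\neq1$, then $u$ acts on $D$ by a scalar other than $1$, so $p\in Y$. Consider a summand indexed by $(b,b')\in B$. When $u$ has order two or three, Lemmas \ref{local}(1) and \ref{codelemma}(3) give
\[ \Delta\ge3-\frac{\nu(b)+\nu(b')}{10}\ge\frac{21}{10}\qquad\text{or}\qquad \Delta\ge\frac83+\frac{\nu(b)+\nu(b')}{15}\ge\frac{31}{15}, \]
respectively. When $u$ has order six, Lemma \ref{local}(1) gives
\[ \Delta\ge\frac53+\frac{|b|+|b'|}6, \]
and this is at least $\frac{61}{30}$ unless $b=b'=0$.

In that last case $p=1$. The lowest weight of $A_0^u$ is $\frac56$, and its weight space is the one-dimensional lowest weight space of $V_u$. Lemma \ref{torsion} removes the state with $h=\bar h=\frac56$. The next weight of $A^u_0$ is $\frac76$, and $h-\bar h\in\Z$, so every other state has $\Delta\ge\frac73$.
\end{proof}

\section{The spectrum II}\label{spec2}

We now suppose that $u\in R$ and $u\notin R_0$. Then $u$ permutes the six factors in cycles of a common length $\ell$, and $u^\ell$ acts on each factor as $\phi_m$ for some $m$ of order $n$. The order of $u$ is $\ell n$. Writing $u=r^it^k$, and recalling that $r^6$ acts on each factor as $\phi_2$, we see that
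\[ (\ell,n)\in\{(1,4),\ (1,12),\ (2,4),\ (2,12),\ (3,1),\ (3,2),\ (3,4),\ (6,4)\}. \]

Let $g$ be an automorphism of $U^{\otimes\ell}$ that permutes the factors cyclically, and let $\phi$ be the action of $g^\ell$ on one factor. The irreducible $g$-twisted modules are obtained from the irreducible $\phi$-twisted $U$-modules by the substitution $z\mapsto z^{1/\ell}$ \cite{BDM,KW}. The underlying vector space is unchanged, and a vector of weight $h$ acquires the weight
\begin{equation}\label{cycle}
\frac16\Big(\ell-\frac1\ell\Big)+\frac h\ell.
\end{equation}
An irreducible twisted $A$-module is a tensor product of such modules, one for each cycle.

\begin{Lemma}\label{free}
No irreducible $u$-twisted $A$-module occurs more than once in $V_u$.
\end{Lemma}

\begin{proof}
Apply (O2) to $H=Z\rtimes\langle u\rangle$, for which $V^H=A^{\langle u\rangle}$. The subgroup $Y$ has index five in $Z$, and $u$ fixes no non-zero element of $Y$ by \eqref{action}. So $C_Z(u)$ has order $1$ or $5$, and $C_H(u)$ is cyclic. Its irreducible projective representations are one-dimensional, and therefore $V_u$ is multiplicity free as a module for $A^{\langle u\rangle}$.
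\end{proof}

\begin{Proposition}\label{outer}
Let $u\in R$ with $u\notin R_0$, and let $p\in C_P(u)$. Every state of $\cH_{pu}$ has $\Delta\ge\frac{289}{144}$.
\end{Proposition}

\begin{proof}
Suppose first that $p\neq1$. By \eqref{action}, this happens only when $u$ has order three and $p=d\in D$ has exactly one non-zero coordinate. Then $\ell=3$, and all twelve values $e_j(d)$ and $e_j(\alpha(d))$ are non-zero. Since $(du)^3=d^3$, Lemma \ref{local}(3) and \eqref{cycle} show that both $h$ and $\bar h$ are at least $2(\frac49+\frac1{15})=\frac{46}{45}$. So $\Delta\ge\frac{92}{45}$.

From now on $p=1$, and $\cH_u\subseteq V_u\otimes V_u'$. We claim that the weights of $V_u$ are bounded below by the following numbers $h_u$:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc|ccc}
(\ell,n)&(1,4)&(2,4)&(3,4)&(6,4)&(3,2)&(1,12)&(2,12)&(3,1)\\ \hline
h_u&\frac98&\frac{33}{32}&\frac{73}{72}&\frac{289}{288}&\frac{19}{18}&\frac{23}{24}&\frac{95}{96}&\frac89
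\end{array}
\]
We claim further that in the last three cases the weights lie in $h_u+\frac1{\ell n}\Z_{\ge0}$, and that the space of weight $h_u$ has dimension at most one.

When $n$ is $4$ or $12$, there is only one irreducible $u$-twisted $A$-module, and it equals $V_u$ by Lemma \ref{free}. By \eqref{cycle}, its lowest weight is $1-\ell^{-2}+6h\ell^{-2}$, where $h$ is the lowest weight in Lemma \ref{local}(2). This proves the claims in these six cases.

When $\ell=3$ and $n\le2$, an irreducible constituent of $V_u$ is labeled by a word $b\in\F_5^2$, with one entry for each cycle. We define $|b|$ and $\nu(b)$ as before. By Lemma \ref{local}(1) and \eqref{cycle}, the lowest weight of the constituent is
\[ \frac89+\frac{|b|}3\quad\text{if }n=1,\qquad\qquad \frac{19}{18}-\frac{\nu(b)}{30}\quad\text{if }n=2. \]
By (O1), the denominator of this weight is prime to $5$. For $n=2$ this forces $\nu(b)=0$. For $n=1$ it forces $|b|\in\Z$, and the weight $\frac89$ arises only from the vacuum of $U^{\otimes2}$, which occurs at most once by Lemma \ref{free}. This proves the claims.

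In the first five cases of the table we conclude that $\Delta\ge2h_u\ge\frac{289}{144}$. In the last three, the order of $u$ is divisible by three, so Lemma \ref{torsion} removes the state with $h=\bar h=h_u$. Since $h-\bar h\in\Z$, every other state has $\Delta\ge2h_u+\frac2{\ell n}$. The three values of this bound are $\frac{25}{12}$, $\frac{33}{16}$, and $\frac{22}9$.
\end{proof}

Propositions \ref{inner} and \ref{outer} cover every conjugacy class of $G$. Combining them with Proposition \ref{theory}, and noting that $\frac{61}{30}>\frac{289}{144}=2+\frac1{144}$, we obtain the following form of the Main Theorem.

\begin{Theorem}
The theory $\cH$ is a unitary rational conformal field theory with $c=\bar c=24$. It has a unique vacuum, and every non-vacuum Virasoro primary has scaling dimension at least $2+\frac1{144}$.
\end{Theorem}

\begin{remark}
The theory $\cH$ is not holomorphically factorized, since a holomorphic vertex operator algebra of central charge $24$ has primaries of weight at most two. Thus the optimality of the moonshine theory among factorized theories does not extend to conformal field theories in general.
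\end{remark}

\end{document}
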